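\documentclass[letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\title[Affine Symmetric Pairs and Orthogonal Instantons]{A Geometric Realization of Affine Symmetric Pairs\\ by Orthogonal Instantons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{Th}{Theorem}
\newtheorem{Lemma}[Th]{Lemma}
\newtheorem{Coro}[Th]{Corollary}
\newtheorem{Prop}[Th]{Proposition}
\newtheorem{Eg}[Th]{Example}

\def\Hom{\operatorname{Hom}}
\def\Ext{\operatorname{Ext}}
\def\End{\operatorname{End}}
\def\Res{\operatorname{Res}}
\def\Fock{\operatorname{Fock}}
\def\IC{\mathrm{IC}}
\def\CC{\mathbb{C}}
\def\II{\mathbb{I}}
\def\OO{\mathcal{O}}
\def\PP{\mathcal{P}}
\def\FF{\mathcal{F}}
\def\fM{\mathfrak{M}}
\def\fN{\mathfrak{N}}
\def\fS{\mathfrak{S}}
\def\fB{\mathfrak{B}}
\def\fP{\mathfrak{P}}
\def\fg{\mathfrak{g}}
\def\fk{\mathfrak{k}}
\def\hg{\widehat{\mathfrak{g}}}
\def\hk{\widehat{\mathfrak{k}}}
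\def\one{\mathbf{1}}
\def\Hmid{H_c^{\mathrm{mid}}}

\begin{document}

\begin{abstract}
Let $X$ be the ALE space attached to a simple Lie algebra $\fg\neq\mathfrak{sl}_2$ of type ADE, and let $\fk\subset\fg$ be the fixed subalgebra of the Chevalley involution. The Uhlenbeck spaces of $SO(2n)$-instantons on $X$ are singular $\sigma$-quiver varieties of affine type. For $n\geq3$ and every holonomy at infinity, we prove that $\iota$Hecke correspondences define an integrable level $n$ action of the affine Lie algebra $\hk$ on their middle intersection homology. We determine the representation when the holonomy lies in a maximal torus. This extends Nakajima's construction for unitary instantons to even orthogonal groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma\subset SL_2(\CC)$ be a finite subgroup of order at least $3$. Let $X$ be the minimal resolution of $\CC^2/\Gamma$, and let $\fg$ be the corresponding Lie algebra of type ADE. In \cite{N94,N98}, Nakajima constructed an action
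\begin{equation}\label{nakajima}
\hg\longrightarrow\End\big(\Hmid(\fM(U))\big),
\end{equation}
where $\fM(U)$ is the resolved moduli space of $U(n)$-instantons on $X$ with holonomy $U$ at infinity, taken over all Chern classes. The representation is integrable of level $n$. Its character is therefore modular, which was one of the tests of $S$-duality in \cite{VW}.

It is natural to ask what replaces \eqref{nakajima} for other gauge groups. Orthogonal instantons are the fixed points of an involution $\sigma$ on unitary ones. Motivated by \cite{BKLW}, Li \cite{Li} studied the fixed loci of such involutions on quiver varieties of finite type. He conjectured that the top homology of their Steinberg varieties receives a homomorphism from a symmetric subalgebra $\fk\subset\fg$. Xiong \cite{Xiong} introduced $\iota$Hecke correspondences and proved a version of this conjecture for constructible functions in type AIII, leaving the representation unidentified. Twisted Yangians were realized on smooth $\sigma$-quiver varieties in \cite{Li,N25,SY}.

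To allow all instanton numbers one needs $\sigma$-quiver varieties of affine type, and these are singular. Nakajima \cite[\S1]{N25} singles out the singular case as an important problem. He also remarks that, for general gauge groups, it is unclear which algebra should act on the equivariant intersection cohomology when $X$ has type D or E.

We settle the middle degree form of this problem for $SO(2n)$, $n\geq3$. Let $\fk$ be the fixed subalgebra of the Chevalley involution, and put $\hk=\fk[t^{\pm1}]\oplus\CC c\subset\hg$. Let $\fS(W)$ be the Uhlenbeck space of $SO(2n)$-instantons on $X$ with holonomy $W$. Our main result, Theorem \ref{main}, is an action
\begin{equation}
\hk\longrightarrow\End\big(IH_c^{\mathrm{mid}}(\fS(W))\big),\qquad c\longmapsto n,
\end{equation}
for every $\Gamma$ and every $W$. It has these properties.
\begin{itemize}
\item The generators act by modifying orthogonal bundles along the exceptional curves. They are top-dimensional cycles in the Steinberg variety, so we obtain an affine form of Li's conjecture.
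\item The representation is a direct sum of integrable highest weight modules. It has a basis of Lagrangian cycles.
\item If $W$ lies in a maximal torus, we find all the highest weights (Theorem \ref{weights}). For example, for type $E_8$ and trivial $W$ we get the $\widehat{\mathfrak{so}}_{16}$-module $L(n\Lambda_0)\oplus L(n\Lambda_8)$.
\end{itemize}
Note that $\hk$ is not the fixed subalgebra of the Chevalley involution of $\hg$, which one might expect by analogy with finite type. Our involution fixes $t$ and $c$.

For cyclic $\Gamma$, the answer is suggested by the convolution conjecture of Braverman and Finkelberg \cite{BF} together with level-rank duality; the unitary case of that conjecture is proved in \cite{N09}. This reasoning does not apply in types D and E.

The proof uses several ideas from earlier work. Hecke operators along curves on a surface go back to \cite{GKV}. Hyperbolic restriction on Uhlenbeck spaces, and the comparison of different Levi subgroups, come from Braverman, Finkelberg and Nakajima \cite{BFN}. Our residue is a singular version of the Lagrangian residue of \cite{MO}, and the rank one computation is due to Carlsson and Okounkov \cite{CO}. The main difficulty is the contribution of point-like instantons to an $\iota$Hecke correspondence. We show that it is forced by compatibility with the two Levi subgroups $GL_n\subset SO(2n)$.

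We do not treat odd orthogonal or symplectic gauge groups. When $W$ does not lie in a torus, we construct the representation but do not determine its decomposition.

\section{Nakajima quiver varieties}

Let $C_i$ ($i\in\II$) be the exceptional curves of $X$. We identify $H_2(X;\CC)$ with the Cartan subalgebra $\mathfrak h$ by $C_i=\alpha_i$, so that $(\alpha_i,\alpha_j)=c_{ij}=-C_i\cdot C_j$. Colour $\II$ black and white so that adjacent vertices have different colours. Throughout, $n\geq3$ and cohomology has complex coefficients.

Let $\bar X=X\cup D$ be the orbifold compactification by $D=[\mathbb P^1/\Gamma]$. For a $\Gamma$-module $U$, a \emph{framed sheaf} is a torsion-free sheaf $F$ on $\bar X$, locally free near $D$, with an isomorphism $F|_D\cong U\otimes\OO_D$. A \emph{framed morphism} is one which is the identity on $D$. Since $D$ has positive normal bundle, any two framed sheaves satisfy
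\begin{equation}\label{vanish}
\Hom(F',F(-D))=\Ext^2(F',F(-D))=0.
\end{equation}
Applying this to $F$ and $F(-C_i)$, we see that restriction to $C_i$ is a smooth morphism from framed bundles to the stack of bundles on $\mathbb P^1$. The same holds for orthogonal bundles.

Let $\fM(U)$ be the moduli space of framed sheaves with all Chern classes, and $\fM^\circ(U)$ its locally free locus. Let $J\subseteq\II$ be empty or connected. Contracting the curves $C_j$, $j\in J$, gives an orbifold $\bar X_J$. If $J\neq\emptyset$, it has one new orbifold point $p$, with group $\Gamma_J$. We recall the following facts.

\begin{Prop}[\cite{N94,N98,N07,N09,CB}]\label{known}\leavevmode
\begin{enumerate}
\item For fixed Chern classes, $\fM(U)$ is a smooth connected symplectic quiver variety of affine type, or is empty.
\item A stability parameter $\zeta_J$ vanishing on $\delta$ and on the $\alpha_j$, $j\in J$, gives the Uhlenbeck space $\fN_J(U)$ of $\bar X_J$. Writing $\fN=\fN_\emptyset$, there are projective morphisms
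$$\fM(U)\xrightarrow{\ \rho\ }\fN(U)\xrightarrow{\ \pi_J\ }\fN_J(U).$$
\item Put $\pi=\pi_\II$. The scaling action contracts $\fN_\II(U)$ to a point $o$. The map $\pi\rho$ is semismall, and its fibre over $o$ is Lagrangian. The character of $\Hmid(\fM(U))$ is that of the irreducible integrable $\hg$-module attached to $U$.
\end{enumerate}
\end{Prop}

The ADHM monad \cite[\S5]{BFG} and the McKay equivalence \cite{KV} identify the $\zeta_J$-semistable representations with an open substack of framed complexes on $\bar X_J$, compatibly with morphisms. The polystable objects are
\begin{equation}\label{polystable}
\mathcal E=F\oplus\mathcal T[-1],
\end{equation}
where $F$ is a framed bundle and $\mathcal T$ is a semisimple sheaf of finite length. The simple sheaves at $p$ are rigid. Up to shift, the nontrivial ones correspond to the sheaves $\OO_{C_j}(-1)$ on $X$.

For $J\neq\emptyset$ we take the direct limit of the spaces $\fN_J(U)$ under adding simple sheaves at $p$. A point is then a pair $(F,Z)$, with $Z$ an effective $0$-cycle on $X_J\setminus\{p\}$. Each argument below involves finitely many Chern classes, so it takes place in one term of this limit.

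For $m\in\mathbb Z$, the \emph{Hecke correspondence} is
$$\fP_{i,m}=\{(F,F')\in\fM^\circ(U)^2: F'\subset F,\ F/F'\cong\OO_{C_i}(-m-1)\}.$$
The first factor of a correspondence is always its source. We say that a subvariety of a product is \emph{half-dimensional} if it is so for each choice of Chern classes.

\begin{Lemma}\label{irreducible}
For fixed Chern classes, $\fP_{i,m}$ is smooth, half-dimensional and irreducible, or is empty.
\end{Lemma}

\begin{proof}
Put $C=C_i$, $S=\OO_C(-m-1)$ and $K=\ker(F|_C\to S)$. Smoothness of restriction to $C$ shows that $\fP_{i,m}$ is smooth. It also shows that, at the generic point of each component, the degrees $k_a$ of the summands of $K$ differ by at most one.

The relative tangent complexes of the two projections are $R\Hom_C(K,S)$ and $R\Hom_C(S(-C),K)$. Their Euler characteristics are opposite, which gives the dimension. The first projection is smooth where all $k_a\leq-m$, and the second where all $k_a\geq-m$. Hence one projection, determined by $\deg K$, is dominant on every component. Its target is irreducible and its fibres are open subsets of projective spaces. So there is only one component.
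\end{proof}

\section{Cycles and residues}

Let $\pi:Y\to B$ and $\pi':Y'\to B$ be proper, and let $\mathcal K,\mathcal K'$ be perverse sheaves on $Y,Y'$. With $Z=Y\times_BY'$ we have
$$\Ext^*(\pi_*\mathcal K,\pi'_*\mathcal K')=H^*_Z(Y\times Y',\mathbb D\mathcal K\boxtimes\mathcal K').$$
So it makes sense for a morphism to be supported on a closed subset $Z'\subseteq Z$.

\begin{Lemma}\label{cycles}
Suppose that $Y,Y'$ have even-dimensional strata, each semismall over $B$. Suppose that their IC sheaves are constructible for these strata and have stalks in even degrees. Then $\pi_*\IC$ and $\pi'_*\IC$ are semisimple perverse sheaves. Morphisms between them supported on $Z'$ are the same as half-dimensional cycles in $Z'\cap(Y^\circ\times Y'^\circ)$, where $\circ$ denotes the open strata.
\end{Lemma}

\begin{proof}
The first claim is the decomposition theorem for stratified semismall maps. The set $Z'$ meets a stratum $\Sigma$ of $Y\times Y'$ in dimension at most $\frac12\dim\Sigma$. If $\Sigma$ is not open, parity shows that the $!$-restriction of $\IC$ to $\Sigma$ lies in degrees $\geq2-\dim\Sigma$. So $\Sigma$ contributes to $H^*_{Z'}$ only in degrees $\geq2$. Hence $H^0_{Z'}$ can be computed on the open strata.
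\end{proof}

Now let a torus $T$ act on all the data, the varieties being equivariantly quasi-projective. For a cocharacter $\xi$, let $\Phi_\xi$ be hyperbolic restriction to $Y^\xi$ \cite{Braden}, and put $\PP_\xi=\pi_*\Phi_\xi\mathcal K$. Call $(Y,\mathcal K)$ \emph{admissible} if every $\PP_\xi$, including $\PP=\pi_*\mathcal K$, is perverse. Then $(B,\PP)$ is also admissible, because $\Phi_\xi\PP$ has a filtration with associated graded $\PP_\xi$.

The $!$-restriction of $\mathcal K$ to $Y^\xi$ maps to both $\mathcal K$ and $\Phi_\xi\mathcal K$. In the equivariant derived category, both maps become isomorphisms once we invert finitely many characters not vanishing on $\xi$. Thus, for generic $\xi$, a morphism $\phi:\PP\to\PP'$ of admissible pairs localizes to an element of degree zero in
$$\Ext^*(\PP_\xi,\PP'_\xi)\otimes\CC(\mathfrak t).$$
We define $\Res\phi$ to be its component in $\Ext^0$. There are no negative Ext groups, so $\Res$ respects composition. For arbitrary $\xi$, we write $\Res_\xi$ for the same construction with the one-dimensional torus $\xi$.

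By construction, residues commute with products and \'etale base change. They commute with pushing forward the base when admissibility is retained. A morphism supported on $Z'$ has residue supported on the fixed locus of $Z'$.

\begin{Prop}\label{residue}
The residue is constant, that is, $\Res\phi\in\Hom(\PP_\xi,\PP'_\xi)$. If $\eta$ lies in the closure of the chamber of $\xi$, then $\Res=\Res\circ\Res_\eta$.
\end{Prop}

\begin{proof}
Let $\gamma$ be a primitive character, let $\eta$ be generic in $\ker\gamma$, and let $\xi_\pm$ be generic and close to $\eta$ on the two sides. The localization of $\phi$ at $\eta$ has the form $\sum f_a\psi_a$. Here $f_a\in\CC(\mathfrak t)$ has no pole along $\ker\gamma$, and $\psi_a\in\Ext^{k_a}_{T/\ker\gamma}(\PP_\eta,\PP'_\eta)$ with $k_a\geq0$.

After localizing further at $\xi_\pm$, the $\Ext^0$-component of $\psi_a$ is a constant times $\gamma^{k_a/2}$. So the residues for $\xi_\pm$ have no pole along $\ker\gamma$. The same degree count shows that these two residues are conjugate by constant isomorphisms. The set of poles is therefore independent of the chamber, and hence empty. A regular function of degree zero is constant.

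For the second claim, let $a$ be a coordinate on $\mathfrak t$ with $a(\eta)=1$. Expand the localization of $\phi$ at $\eta$ as $\sum_{k\geq0}\psi_ka^{-k}$, with $\psi_k\in\Ext^{2k}_{T/\eta}$ and $\psi_0=\Res_\eta\phi$. Localize at $\xi$, take the $\Ext^0$-component, and let $a\to\infty$.
\end{proof}

On smooth loci we identify $\Phi_\xi$ of the constant perverse sheaf with the constant perverse sheaf by the Thom isomorphism. There, localization restricts a class and divides it by $e(N^+)e(N'^-)$. These are the Euler classes of the positive normal bundle of the source and the negative normal bundle of the target.

Suppose that $\phi$ is the class of a smooth subvariety, or the Euler class of a bundle with a section. Let $\Theta$ be its (virtual) relative tangent bundle over the source. Consider a fixed component whose (virtual) dimension is half. In our applications all weights are roots, so the constant leading coefficient in the localization formula is a sign. We obtain
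\begin{equation}\label{sign}
\Res\phi=(-1)^{\operatorname{rk}\Theta^-}\cdot[\text{(virtual) fixed locus}],
\end{equation}
where $\Theta^-$ is the part of negative weight. For Euler classes we use this only as an equality in cohomology.

\section{Geometric realization of $\hg$}

Let $U=U_1\oplus\cdots\oplus U_n$ be a sum of characters of $\Gamma$. The torus $T=(\CC^\times)^n$ acts on $\fM(U)$. We choose the chamber in which $\Hom(U_l,U_j)$ has negative weight for $l<j$. The fixed loci of cocharacters are products of spaces of the same kind, so the constant sheaf is admissible over $\fN(U)$ and over $\fN_\II(U)$.

A $T$-fixed sheaf is a sum $\bigoplus L_j\otimes I_j$ of line bundles tensored with ideal sheaves of points. Define $\lambda_j$ by $(\lambda_j,\alpha_i)=\deg L_j|_{C_i}$. It runs over a coset $\nu_j$ of the root lattice in the weight lattice. By \cite{N99},
$$\FF(U):=\Hmid(\fM(U)^T)=\bigoplus_\lambda e^\lambda\otimes\Fock(\CC^n),\qquad
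\Fock(N)=\operatorname{Sym}\Big(\bigoplus_{k>0}\mathfrak h\otimes N\Big).$$
To fix signs, let $\mathfrak q_k(\gamma)$ be Nakajima's creation operator on the $j$-th Hilbert scheme, and let $\mathfrak q_k^t(\gamma)$ be its transpose. Put
$$\mathfrak a_{-k}(\gamma\otimes e_j)=(-1)^{k(j-1)}\mathfrak q_k(\gamma),\qquad
\mathfrak a_k(\gamma\otimes e_j)=(-1)^{kj}\mathfrak q^t_k(\gamma).$$
Then $[\mathfrak a_k(\beta),\mathfrak a_{-k}(\beta')]=k(\beta,\beta')$, where the $e_j$ are orthonormal. Set
$$\mathsf Y(\beta)=\exp\Big(\sum_{k>0}\frac{\mathfrak a_{-k}(\beta)}k\Big)\exp\Big(-\sum_{k>0}\frac{\mathfrak a_k(\beta)}k\Big).$$
Let $X_m(\beta)$ send $e^\lambda$ to $e^{\lambda+\beta}$ and act on the Fock space by the part of $\mathsf Y(\beta)$ of degree $-m-1-(\beta,\lambda)$. Define signs
$$s_{ij}=(-1)^{\sum_{l<j}(1+(\alpha_i,\lambda_j+\lambda_l))},\qquad
\tau_i=\begin{cases}(-1)^{c_1\cdot C_i},&i\text{ black},\\1,&i\text{ white}.\end{cases}$$
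Two of the operators $\tau_is_{ij}e^{\alpha_i\otimes e_j}$ anticommute if their indices $j$ agree and their indices $i$ are adjacent. Otherwise they commute. By the Frenkel--Kac construction \cite[\S14.8]{Kac}, the formulas
\begin{equation}\label{FK}
(E_it^m)^{(j)}=\tau_is_{ij}X_m(\alpha_i\otimes e_j),\qquad
(F_it^m)^{(j)}=\tau_is_{ij}X_m(-\alpha_i\otimes e_j)
\end{equation}
identify $\FF(U)$ with the tensor product $\mathsf L_{\nu_1}\otimes\cdots\otimes\mathsf L_{\nu_n}$ of level one $\hg$-modules.

\begin{Prop}\label{EF}
There are half-dimensional cycles $\mathsf E_{i,m}$ in the fibre product $\fM(U)\times_{\fN_\II(U)}\fM(U)$, supported on pairs $F'\subset F$ and equal to $[\fP_{i,m}]$ on the locally free locus, with the following property. Put $\mathsf F_{i,m}=(-1)^{1+nm+c_1\cdot C_i}\,\mathsf E_{i,-m}^t$. Then, on $\FF(U)$,
$$\Res\mathsf E_{i,m}=\sum_js_{ij}X_m(\alpha_i\otimes e_j),\qquad
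\Res\mathsf F_{i,m}=\sum_js_{ij}X_m(-\alpha_i\otimes e_j).$$
These cycles do not depend on the order of the $U_j$.
\end{Prop}

\begin{proof}
Put $C=C_i$ and $S=\OO_C(-m-1)$, and consider pairs with $[F]-[F']=[S]$. Their dimension vectors differ by a real root $\beta$. We use the construction of \cite[\S5]{N98}. The bundle $\Ext^1(F',F(-D))$ has a section whose zero scheme parametrizes framed morphisms $F'\to F$. It also has a cosection, which vanishes where there is a framed morphism $F\to F'$. Such a morphism cannot exist here, so the kernel $\mathbb E$ of the cosection is a bundle. It contains the section, and its rank is half the dimension.

Deform the complex moment map along a generic line in $\beta^\perp$. The bundle and its section extend, since the cosection takes the value $\pm\zeta_\CC\cdot\beta=0$ on the section. For $\zeta_\CC\neq0$ on this line there is only one simple unframed module. So two modules joined by a framed morphism have semisimplifications which differ only by that module, and it tends to the origin with $\zeta_\CC$. The specialization of the localized Euler class of $\mathbb E$ is therefore a cycle in the required fibre product. We call it $\mathsf E_{i,m}$. On the locally free locus it equals $[\fP_{i,m}]$ by Lemma \ref{irreducible}.

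The intersection form on $\FF(U)$ is nondegenerate, so we may compute the residue in cohomology. On a fixed component meeting the support, $L'_j=L_j(-C)$ for one $j$, and $L'_l=L_l$ for $l\neq j$. The fixed part of $\mathbb E$ is the sum of the classes $\chi(\mathcal L)-\chi(I'_l,I_l\otimes\mathcal L)$ with $\mathcal L=L_l\otimes L_l'^{-1}$. As $K_X$ is trivial, \cite[Theorem 1]{CO} says that the top Chern class of such a class, read as an operator from $I'_l$ to $I_l$, is
$$\exp\Big(\sum_k\frac{(-1)^{k-1}}k\mathfrak q_k(\mathcal L)\Big)\exp\Big(\sum_k\frac1k\mathfrak q^t_k(\mathcal L)\Big).$$
For $l\neq j$ this is the identity. For $l=j$ it is $(-1)^{j\Delta}\mathsf Y(-\alpha_i\otimes e_j)$, and its transpose is $(-1)^{(j-1)\Delta}\mathsf Y(\alpha_i\otimes e_j)$. Here $\Delta$ is the change in the number of points. With $d_l=(\alpha_i,\lambda_l)$ we have $\Delta\equiv m+1+d_j\pmod 2$.

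Up to a trivial line, the virtual relative tangent bundle is $\chi(F',S)$ over $F$, and $-\chi(S,F)$ over $F'$. So the sign in \eqref{sign} is $(-1)^{\sum_{l<j}(m+d_l)}$ for $\mathsf E_{i,m}$, and $(-1)^{\sum_{l>j}(m+d_l)}$ for $\mathsf E^t_{i,-m}$. Including the sign in the definition of $\mathsf F_{i,m}$, the total is $s_{ij}$ in both cases.
\end{proof}

The \emph{Cartan component} of a tensor product of irreducible highest weight modules is the submodule generated by the product of the highest weight vectors.

\begin{Coro}\label{cartan}
The residue identifies $\Hmid(\fM(U))$, with the action of $\tau_i\mathsf E_{i,m}$ and $\tau_i\mathsf F_{i,m}$, with the Cartan component of $\FF(U)$.
\end{Coro}

\begin{proof}
Elements of $\Hmid(\fM(U))$ are morphisms from the skyscraper sheaf $\CC_o$ to a semisimple perverse sheaf. Nonzero ones split, so $\Res$ is injective. Its image is a $\hg$-submodule. It contains the product of the highest weight vectors, which comes from a zero-dimensional component. Now compare characters using Proposition \ref{known}.
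\end{proof}

Put $\one=e_1+\cdots+e_n$, and let $\bar e_j$ be the projection of $e_j$ to $\one^\perp$.

\begin{Lemma}\label{shape}
Fix source and target Chern classes such that $c_1$ changes by $\mp C_i$. Let $\phi$ be a morphism between the corresponding summands of $(\pi\rho)_*\IC$. Assume that it is supported on pairs with $F'^{\vee\vee}\subset F^{\vee\vee}$ (upper sign) or $F'^{\vee\vee}\supset F^{\vee\vee}$ (lower sign).

Then there is an operator $A=(A_{k'k})$ on $\Fock(\CC\one)=\bigoplus_k\Hmid(X^{[k]})$, independent of the order of the $U_j$, with the following property. On $\FF(U)$, the only blocks of $\Res\phi$ go from $e^\lambda$ to $e^{\lambda\pm\alpha_i\otimes e_j}$, and they are the corresponding blocks of
$$s_{ij}\,\mathsf Y(\pm\alpha_i\otimes\bar e_j)\otimes A\qquad\text{on }\Fock(\one^\perp)\otimes\Fock(\CC\one).$$
If $\phi$ vanishes on the locally free locus, then $A_{00}=0$.
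\end{Lemma}

\begin{proof}
The map $\rho$ is semismall, all strata are relevant, and its fibres are irreducible \cite{Bar}. The fundamental classes of the fibres give an isomorphism
\begin{equation}\label{baranovsky}
\rho_*\IC_{\fM(U)}\cong\bigoplus_k\operatorname{add}_*\IC_{\fN(U)\times X^{[k]}}.
\end{equation}
In particular the pairs on the right are admissible.

We first compute the residue of \eqref{baranovsky}. Near $(F,\sum k_xx)$, the map $\rho$ is equivariantly the product of a vector space and of the corresponding maps for $\CC^2$; see \cite[\S2.7]{N09} or the proof of Proposition \ref{slice}. So it suffices to consider a cycle $kx$. The multiplicity space of $\rho_*\IC_{\fM(U)^T}$ there is $\CC^n$, where $e_j$ is $(-1)^{k(j-1)}$ times the class of the $j$-th punctual Hilbert scheme.

Near that Hilbert scheme, the punctual Quot scheme is a vector bundle over it, containing each weight $\Hom(U_l,U_j)$, $l\neq j$, exactly $k$ times. By \eqref{sign}, the class of the Quot scheme has residue $\one$, and its transpose has residue $\pm(\one,-)$. Hence \eqref{baranovsky} induces the decomposition $\Fock(\CC^n)=\Fock(\one^\perp)\otimes\Fock(\CC\one)$.

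Now apply Lemma \ref{cycles} to the right side of \eqref{baranovsky}. On the open strata, the fibre product is the product of the fibre products for bundles and for Hilbert schemes. By the support condition and Lemma \ref{irreducible}, the $(k',k)$-block of $\phi$ is the product of a single Hecke correspondence, or its transpose, with a cycle on $X^{[k]}\times X^{[k']}$. The latter cycle defines $A_{k'k}$, where for transposes we include the sign used in $\mathsf F$.

The residue of the Hecke factor is found by applying this to the $(0,0)$-block of $\mathsf E$ or $\mathsf F$. By Proposition \ref{EF}, it is $s_{ij}\mathsf Y(\pm\alpha_i\otimes\bar e_j)$.
\end{proof}

\section{$\sigma$-quiver varieties}

Let $W$ be a $\Gamma$-module of dimension $2n$ with an invariant nondegenerate symmetric form. Then $\sigma(F)=F^\vee$ is a symplectic involution of $\fM^\circ(W)$. By \eqref{vanish}, its fixed locus $\fS^\circ(W)$ is the moduli space of framed orthogonal bundles. Such a bundle has trivial determinant, because $\operatorname{Pic}X$ is torsion-free. So $\fS^\circ(W)$ is empty unless $\det W$ is trivial.

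The \emph{$\sigma$-quiver variety} $\fS(W)$ is the closure of $\fS^\circ(W)$ in $\fN(W)$. Let $\mathcal U^k$ be the analogous Uhlenbeck space of $SO(2n)$-bundles on $\CC^2$ with $c_2=2k$.

Call $W$ \emph{toral} if $W=U\oplus U^*$ with $U$ a sum of characters. Then $T$ is a maximal torus of $SO(W)$ and acts on $\fS(W)$. The fixed locus of the cocharacter $(1,\dots,1)$ is homeomorphic to $\fN(U)$, through $(G,Z)\mapsto(G\oplus G^\vee,2Z)$.

\begin{Prop}\label{slice}
Let $y=(F,Z)$ lie in $\pi_J(\fS(W))$. Then $F$ is orthogonal and $Z=2\sum k_xx$. Let $W_p$ be the fibre of $F$ at $p$, an orthogonal $\Gamma_J$-module. \'Etale locally over $y$, the map $\pi_J$ on $\fS(W)$ is isomorphic to the map $\mathrm{id}\times\pi\times\mathrm{id}$ on
$$H^1(\mathfrak{so}(F)(-D))\times\fS(W_p)\times\prod_x\mathcal U^{k_x}$$
over the origin. The middle factor is omitted if $J=\emptyset$.

The isomorphism preserves strata. For toral $W$ it can be chosen equivariant for any subtorus fixing $y$. If moreover $J=\emptyset$, it is compatible with the resolutions $\fM(U)$ of the fixed loci $\fN(U)$.
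\end{Prop}

\begin{proof}
Work in a term of the direct limit with $c_1=0$. Derived duality on $\bar X_J$ preserves the polystable objects, and hence the semistable ones. It induces an involution of $\fN_J(W)$ fixing $y$. Let $\mathcal E$ be the object \eqref{polystable} over $y$, and put $H=\operatorname{Aut}\mathcal T$. Let $\tilde H$ be the reductive group generated by $H$, the given torus, and an isomorphism $\mathcal E\cong\mathcal E^\vee$.

Restrict $\mathcal E$ to the completions at the points of the support of $\mathcal T$. In $R\Hom(\mathcal E,\mathcal E(-D))$ this changes only the summand $R\Hom(F,F(-D))$. By \eqref{vanish}, restriction is bijective on $\Ext^2$, and surjective on $\Ext^1$ with kernel $\Ext^1(F,F(-D))$. So the map of deformation functors is smooth. The $\tilde H$-equivariant miniversal deformation of $\mathcal E$ is thus the product of this kernel and the local miniversal deformations.

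The same argument applies to $F_x\otimes\OO\oplus\mathcal T_x[-1]$ on $\mathbb P^2$, or on $[\mathbb P^2/\Gamma_J]$ if $x=p$. In these cases the kernel is zero. Hence our stack has the same equivariant completion as the product of $\Ext^1(F,F(-D))$ with these model stacks.

Stacks with affine stabilizers which have isomorphic completions at points with reductive stabilizers have a common \'etale neighbourhood \cite[Theorem 4.19]{AHR}. Together with Luna's fundamental lemma, this gives an affine $\tilde H$-scheme $N$ such that $[N/H]$ is obtained from either stack by an \'etale base change to $N/\!/H$. On both sides, $\fN$ becomes the GIT quotient of $N$ for the restriction of $\zeta_\emptyset$ to $H$. This identifies the unitary spaces and their strata, and it identifies the involutions on the bases.

A generic bundle with $c_1=0$ is trivial on each $C_j$, so it is pulled back from $X_J$. Thus $\pi_J$ is birational onto its image, and the involutions agree upstairs as well. Take fixed points on the locally free loci, and then closures. This gives the product. The multiplicities in $Z$ are even because framed orthogonal bundles on $\mathbb P^2$ have even $c_2$.

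Finally, at a point of $\fN(U)$ we can write $\mathcal E=\mathcal G\oplus\mathcal G^\vee$. The locus in $N$ fixed by scaling the two summands inversely and by exchanging them is a slice at $\mathcal G$. On both sides $\fM(U)$ is its GIT quotient.
\end{proof}

\begin{Coro}\label{geometry}
We have $\fS(W)=\bigsqcup_d\fS^\circ(W)\times S^dX$. With its usual strata, it satisfies the hypotheses of Lemma \ref{cycles} over every $\fN_J(W)$. For toral $W$, its IC sheaf is admissible. The Stiefel--Whitney class $w_2(F)\in H^2(X;\mathbb Z/2)$ is locally constant on $\fS(W)$.
\end{Coro}

\begin{proof}
The case $J=\emptyset$ of Proposition \ref{slice} gives the strata. It also reduces two statements to $\mathcal U^k$, where they are known: the stalks of $\IC$ are even \cite[\S7]{BFG}, and $\Phi_\xi\IC$ is perverse \cite[Theorem 4.6.1]{BFN}.

For $J\neq\emptyset$, a fibre of $\pi_J$ on $\fS^\circ(W)^\xi$ is the fibre over $o$ in the transversal slice $\fS^\circ(W_p)^\xi$. This fibre is isotropic by Proposition \ref{known}. So $\pi_J$ is semismall on $\fS^\circ(W)^\xi$. Since $X\to X_J$ is semismall, the same holds on the other strata.

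For the last claim, lift a curve with generic point in $\fS^\circ(W)$ to $\fM(W)$. The bilinear form extends over the special point, since the leading coefficient of a pole would contradict \eqref{vanish}. So we have a family of orthogonal bundles outside finitely many points of $X$. Removing these points does not change $H^2$.
\end{proof}

Let $\mathfrak R(W)$ be the fibre of $\fS^\circ(W)$ over $o$. It consists of the orthogonal bundles which agree with $W\otimes\OO$ away from the exceptional curves. It is the affine counterpart of the variety studied in \cite{Xiong}. Put
$$V(W)=IH_c^{\mathrm{mid}}(\fS(W))=\Hom(\CC_o,\pi_*\IC).$$
By Lemma \ref{cycles}, the Lagrangian components of $\mathfrak R(W)$ form a basis of $V(W)$.

\section{Geometric realization of $\hk$}

Let $\theta$ be the involution of $\fg$ exchanging $E_i$ and $F_i$. Extend it to $\hg$ by fixing $t$ and $c$. Its fixed subalgebra is $\hk$. Put $B_{i,m}=(E_i+F_i)t^m$.

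\begin{Lemma}\label{presentation}
The Lie algebra $\hk$ is presented by the generators $B_{i,m}$, a central element $c$, and the relations
\begin{align}
[B_{i,m},B_{i,l}]&=2m\,\delta_{m,-l}\,c,\label{R1}\\
[B_{i,m},B_{j,l}]&=0&&\text{if }c_{ij}=0,\label{R2}\\
[B_{i,m+1},B_{j,l}]&=[B_{i,m},B_{j,l+1}]&&\text{if }c_{ij}=-1,\label{R3}\\
[B_{i,k},[B_{i,m},B_{j,l}]]&=B_{j,k+m+l}&&\text{if }c_{ij}=-1.\label{R4}
\end{align}
\end{Lemma}

\begin{proof}
The relations hold in $\hk$. Filter by the number of generators $B$. It suffices to show that the leading terms of the relations present $\mathfrak n[t^{\pm1}]$, where $\mathfrak n$ is the positive part of $\fg$. We use induction on the height. Heights one and two are clear.

Suppose that $\beta$ and $\alpha_j+\beta$ are positive roots. By induction and the Jacobi identity,
$$[E_it^k,[E_j,E_\beta]t^{l+m}]=[[E_i,E_j]t^{k+l},E_\beta t^m]+[E_jt^l,[E_i,E_\beta]t^{k+m}].$$
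One of $[E_i,E_j]$ and $[E_i,E_\beta]$ is zero, since otherwise $\alpha_i+\alpha_j+\beta$ would have length zero. Fix $k+l+m$. The left side depends only on $k$, and the right side depends only on $m$ or only on $l$. So both are constant.

Thus a bracket of generators depends on their $t$-degrees only through the sum. In each $t$-degree, the space of the given height is then a quotient of the corresponding part of the free Lie algebra modulo the Serre relations. This proves the claim.
\end{proof}

Define the \emph{$\iota$Hecke correspondence} $\fB_{i,m}$ to be the set of pairs $(F,F')\in\fS^\circ(W)^2$ which agree away from $C_i$ and satisfy
$$F/(F\cap F')\cong\OO_{C_i}(-m-1).$$
By duality, $F'/(F\cap F')\cong\OO_{C_i}(m-1)$. So the transpose of $\fB_{i,m}$ is $\fB_{i,-m}$. The case $m=0$ is the analogue of the correspondence in \cite{Xiong}.

\begin{Lemma}\label{ihecke}
The variety $\fB_{i,m}$ is smooth, closed in $\fS^\circ(W)^2$, and half-dimensional. It lowers $c_2$ by $2m$, lowers the dimension by $4(n-1)m$, and changes $w_2$ by $[C_i]$. If $((F,Z),(F',Z'))$ lies in its closure, then $(F,F')\in\fB_{i,m'}$ for some $m'$.
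\end{Lemma}

\begin{proof}
Put $C=C_i$ and $S=\OO_C(-m-1)$. Giving $F'$ amounts to giving an isotropic subbundle $\ell\cong S^{-1}$ of $F|_C$. Restriction to $C$ is smooth, so $\fB_{i,m}$ is smooth. Its relative tangent complex over $F$ is $R\Hom_C(\ell^\perp/\ell,S)$, of rank $-(2n-2)m$. Over $F'$ the rank is the opposite. This gives the dimensions.

The change in $c_2$ follows from $\chi(F')-\chi(F)=2m$. On a curve meeting $C$ transversally once, the modification has coweight $(1,0,\dots,0)$ and so changes $w_2$. On $C$ itself it changes the degree of $S$ by $2$. This gives the change in $w_2$.

For a limit point, lift to $\fM(W)^2$ as in Corollary \ref{geometry}. The framed morphism $F'\to F(C)$ extends to the limit, and still has rank at most one at the generic point of $C$. Rank zero would give $F=F'$, which is excluded by $w_2$. This proves the last claim, and also closedness.
\end{proof}

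By Lemma \ref{cycles}, $[\fB_{i,m}]$ is an endomorphism of $\pi_{J*}\IC$ whenever $i\in J$. On $\fS(W)$ put $\tau_i=(-1)^{w_2\cdot C_i}$ for black $i$, and $\tau_i=1$ for white $i$. We can now state the main theorem.

\begin{Th}\label{main}
For every $\Gamma$ and every orthogonal $\Gamma$-module $W$ of dimension $2n\geq6$, the assignment
$$B_{i,m}\longmapsto\tau_i\,[\fB_{i,m}],\qquad c\longmapsto n$$
defines an action of $\hk$ on $\pi_*\IC_{\fS(W)}$. The resulting representation $V(W)$ is a direct sum of irreducible integrable highest weight modules.
\end{Th}

To describe $V(W)$, we recall the restrictions to $\hk$ of the level one modules $\mathsf L_\nu$ \cite{KW,KS}. The embedding $\hk\subset\hg$ is conformal at level one. The module $\mathsf L_\nu$ stays irreducible if $\nu\neq-\nu$, and otherwise has two summands. The finite parts of their highest weights are listed below, with each pair of braces giving one $\mathsf L_{\pm\nu}$.
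$$\begin{array}{c|c|c|l}
\fg&\fk&\nu=0&\nu\neq0\\\hline
\mathfrak{sl}_r&\mathfrak{so}_r&\{0,2\varepsilon_1\}&\{\varepsilon_1+\dots+\varepsilon_a\}\ \ (0<a<r/2)\\
&&&\{\varepsilon_1+\dots+\varepsilon_{r/2-1}\pm\varepsilon_{r/2}\}\ \ (r\text{ even})\\
\mathfrak{so}_{2r}&\mathfrak{so}_r^{\oplus2}&\{0,(\varepsilon_1,\varepsilon_1)\}&\{(\varepsilon_1,0),(0,\varepsilon_1)\}\\
&&&\{(s,s)\}\ \ (r\text{ odd})\\
&&&\{(s_\pm,s_\pm)\},\ \{(s_\pm,s_\mp)\}\ \ (r\text{ even})\\
E_6&\mathfrak{sp}_8&\{0,\omega_4\}&\{\omega_2\}\\
E_7&\mathfrak{sl}_8&\{0,\omega_4\}&\{\omega_2,\omega_6\}\\
E_8&\mathfrak{so}_{16}&\{0,\omega_8\}&
\end{array}$$
Here $s$ and $s_\pm$ are the spin weights. The second summand of $\mathsf L_0$ starts in degree one, and all the others start in the lowest degree. We use the invariant form restricted from $\fg$. It is the standard one except in the first row, where $(\varepsilon_a,\varepsilon_a)=\frac12$.

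\begin{Th}\label{weights}
Let $W=U\oplus U^*$ be toral, with classes $\nu_1,\dots,\nu_n$. Then
$$V(W)\cong\bigoplus L(\mu_1+\cdots+\mu_n).$$
The sum runs over all choices of an irreducible $\hk$-summand $L(\mu_j)\subseteq\mathsf L_{\nu_j}$ for each $j$, such that $\mu_j=\mu_l$ whenever $\nu_j=\nu_l$.
\end{Th}

\begin{Eg}
For trivial $W$ there are two summands:
$$\begin{array}{lll}
E_6:&L(n\Lambda_0)\oplus L(n\Lambda_4)&\text{over }\widehat{\mathfrak{sp}}_8,\\
E_7:&L(n\Lambda_0)\oplus L(n\Lambda_4)&\text{over }\widehat{\mathfrak{sl}}_8,\\
E_8:&L(n\Lambda_0)\oplus L(n\Lambda_8)&\text{over }\widehat{\mathfrak{so}}_{16}.
\end{array}$$
Count the Lagrangian components of $\mathfrak R(W)$ with weight $q^{c_2/2}$. Up to a power of $q$, the result is a modular function \cite[Chapter 13]{Kac}. For $E_8$ it begins $1+120q+7380q^2+\cdots$.

The operator $[\fB_{i,-1}]$ sends the trivial bundle to the quadric of isotropic lines in $W$. The self-intersection of this quadric is its Euler characteristic $2n$, in agreement with \eqref{R1}.
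\end{Eg}

\begin{Eg}
Let $\Gamma$ be cyclic of order $r$. Then every $W$ with trivial determinant is toral. A dominant weight $(a_1,a_2,\dots)$ of $SO(r)$ is integrable for $c=n$ exactly when $a_1+|a_2|\leq2n$, where $a_2=0$ if $r=3$. Each such weight is uniquely a sum of the kind in Theorem \ref{weights}. So $\bigoplus_WV(W)$ contains each of these irreducible modules exactly once.
\end{Eg}

The remaining sections prove Theorems \ref{main} and \ref{weights}.

\section{Relations (I)}

In this section $W=U\oplus U^*$ is toral. Put $U'=U_1\oplus\cdots\oplus U_{n-1}\oplus U_n^*$. The cocharacters $\xi=(1,\dots,1)$ and $\xi'=(1,\dots,1,-1)$ have fixed loci $\fN(U)$ and $\fN(U')$. Both lie in the closure of the Weyl chamber $a_1>\cdots>a_{n-1}>|a_n|$, which we use for $\Res$. The next lemma adapts the description of hyperbolic restriction by root data in \cite{BFN}.

\begin{Lemma}\label{twolevis}
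There are isomorphisms $\varphi_U:\Phi_\xi\IC_{\fS(W)}\to\rho_*\IC_{\fM(U)}$, independent of the order of the $U_j$, which equal the Thom isomorphism on $\fM^\circ(U)$ and have the following property. The isomorphism $\FF(U)\to\FF(U')$ given by $\Res\varphi_{U'}\circ(\Res\varphi_U)^{-1}$ is induced by $\lambda_n\mapsto-\lambda_n$ and $e_n\mapsto-e_n$.
\end{Lemma}

\begin{proof}
We recall from \cite[\S4]{BFN} that the hyperbolic restriction of $\IC_{\mathcal U^k}$ to a Levi subgroup $L$ is semisimple. Its multiplicity space along the cycles $kx$ has dimension $n-\operatorname{rk}[L,L]$, and has a basis given by irreducible components of the attracting set.

Take $L=GL_n$. By Proposition \ref{slice}, each multiplicity space of $\Phi_\xi\IC$ is a line with a canonical generator. The same is true of $\rho_*\IC$. Along the stratum of $(G,\sum k_xx)$, let $\varphi_U$ send one generator to $\prod_xb_{k_x}$ times the other. The constants $b_k\neq0$ will be chosen below.

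By the local product structure, it suffices to compare the two residues on $\mathcal U^k$ along the cycles $kx$. Let $M$ be the multiplicity space there for $L=T$. It has dimension $n$.

The restriction to the Levi subgroup of the $j$-th simple root has a canonical summand, the IC sheaf of its own Uhlenbeck space. This gives a vector $u_j\in M$ and a covector $u_j^\vee$. We normalize them by the rank two case of the computation in Lemma \ref{shape}. Since $\varphi_U$ is the Thom isomorphism on bundles, $\Res\varphi_U$ sends both $u_j$ and $u_j^\vee$ to $e_j-e_{j+1}$ for $j<n$. The same holds for $\Res\varphi_{U'}$, with $u_n$ in place of $u_{n-1}$.

This determines $\langle u_j^\vee,u_l\rangle$ unless $\{j,l\}=\{n-1,n\}$. In that case, first restrict to the Levi subgroup containing $SO(4)$. The two vectors come from different isotypic summands, belonging to bundles with instanton numbers $(k,0)$ and $(0,k)$. So the pairing is zero.

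Thus $(\langle u_j^\vee,u_l\rangle)$ is the Cartan matrix of $D_n$. We may identify $M$ with $\CC^n$ so that the $u_j$ and $u_j^\vee$ are the standard simple roots and coroots. Then $\Res\varphi_U$ is the identity on $\one^\perp$, and on $\CC\one$ it is a nonzero scalar proportional to $b_k$. Choose $b_k$ to make this scalar $1$.

The element of $O(2n)$ exchanging the last pair of isotropic lines acts on $\mathcal U^k$. It exchanges the constructions for $\xi$ and $\xi'$, and exchanges $u_{n-1}$ with $u_n$. Hence $\Res\varphi_{U'}=\operatorname{diag}(1,\dots,1,-1)$.
\end{proof}

From now on we use $\varphi_U$ as an identification.

\begin{Prop}\label{freefield}
On $\FF(U)$ we have $\Res[\fB_{i,m}]=\Res(\mathsf E_{i,m}+\mathsf F_{i,m})$.
\end{Prop}

\begin{proof}
Put $\phi=\Res_\xi[\fB_{i,m}]-\mathsf E_{i,m}-\mathsf F_{i,m}$. By Proposition \ref{residue}, we must show that $\Res\phi=0$ on $\FF(U)$.

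We first work on the locally free locus. At a $\xi$-fixed point of $\fB_{i,m}$ we have $F=G\oplus G^\vee$, and $S=\OO_C(-m-1)$ is a quotient of $G$ or of $G^\vee$. So the fixed locus is the union of $\fP_{i,m}$ and the transpose of $\fP_{i,-m}$. On the first part, $R\Hom_C(\ell^\perp/\ell,S)$ has no negative weights. On the second, its negative part is $R\Hom_C(G|_C/\ell,S)$, whose rank is $1+nm+c_1(G)\cdot C$ modulo $2$. By \eqref{sign}, $\phi$ vanishes on the locally free locus.

By Lemma \ref{ihecke}, each component of $\phi$ satisfies the support condition of Lemma \ref{shape}. Consider the block of $\Res\phi$ from $e^\lambda\otimes\Fock_d$ to $e^{\lambda\pm\alpha_i\otimes e_j}\otimes\Fock_{d'}$. Let $A$ be the operator given by that lemma, so $A_{00}=0$. It suffices to show that
\begin{equation}\label{goal}
A_{k'k}=0\qquad\text{for }k\leq d,\ k'\leq d'.
\end{equation}
This statement does not depend on the order of the $U_l$, so we may assume $j<n$.

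Define $\phi'$ and $A'$ in the same way from $U'$. By Proposition \ref{EF} and Lemma \ref{twolevis}, the chosen block of $\Res(\mathsf E_{i,m}+\mathsf F_{i,m})$ is the same for $U$ and for $U'$. So $\Res\phi$ and $\Res\phi'$ have the same block:
$$\big[\mathsf Y(\pm\alpha_i\otimes\bar e_j)\otimes A\big]_{d'd}=\big[\mathsf Y(\pm\alpha_i\otimes\bar e'_j)\otimes A'\big]_{d'd}.$$
Here $A'$ acts on $\Fock(\CC\one')$, where $\one'=(1,\dots,1,-1)$, and $\bar e_j'$ is the projection of $e_j$ to $\one'^\perp$.

Let $\Pi$ be the plane spanned by $\one$ and $\one'$. Since $n\geq3$ and $j<n$, the projection $e$ of $e_j$ to $\Pi^\perp$ is nonzero. Both sides contain the tensor factor $\mathsf Y(\pm\alpha_i\otimes e)$ on $\Fock(\Pi^\perp)$. This factor is nonzero in every bidegree, as one sees on the vectors $1$ and $\mathfrak a_{-k}(\beta)\cdot1$. So the remaining factors on $\Fock(\Pi)$ agree in every bidegree $(k',k)$ with $k'\leq d'$ and $k\leq d$.

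Suppose that $A_{k'k}$ or $A'_{k'k}$ is nonzero in this range, and take $k+k'$ minimal. Then $A_{k'k}$ and $A'_{k'k}$, extended by zero on orthogonal complements, are the same operator on $\Fock(\Pi)$. Its image lies in
$$\Fock(\CC\one)\cap\Fock(\CC\one')=\CC,$$
so $k'=0$. The same argument for the transpose gives $k=0$. But $A_{00}=A'_{00}=0$. This contradiction proves \eqref{goal}.
\end{proof}

\begin{Coro}\label{toral}
For toral $W$, the relations \eqref{R1}--\eqref{R4} hold on $V(W)$ with $c=n$.
\end{Coro}

\begin{proof}
The map $\Res:V(W)\to\FF(U)$ is injective, as in Corollary \ref{cartan}. By \eqref{FK} and Propositions \ref{EF} and \ref{freefield}, it takes $\tau_i[\fB_{i,m}]$ to the diagonal action of $B_{i,m}$ on $\mathsf L_{\nu_1}\otimes\cdots\otimes\mathsf L_{\nu_n}$.
\end{proof}

\section{Relations (II)}

For general $W$ there may be no torus action. We reduce to the toral case by contracting only a chain of curves.

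\begin{Lemma}\label{locality}
Let $j\in J$. The isomorphism of Proposition \ref{slice} can be chosen simultaneously for finitely many Chern classes. It then takes $\fB_{j,m}$ to $\Delta\times\fB_{j,m}\times\Delta$, where $\Delta$ denotes a diagonal, and it preserves $\tau_j$.
\end{Lemma}

\begin{proof}
Construct $N$ in a sufficiently large term of the direct limit. Write the part of $\mathcal T[-1]$ at $p$ as $\bigoplus S_a\otimes V_a$, with $S_a$ simple, and choose decompositions $V_a=V'_a\oplus V''_a$. Since the $S_a$ are rigid, the fixed locus of $\prod GL(V''_a)$ in $N$ consists of the objects $\mathcal E'\oplus\bigoplus S_a\otimes V_a''$. In both models it is a slice for the smaller dimension vector.

Likewise, in both models short exact sequences are described by the attracting loci of cocharacters of $H$. So over $N/\!/H$ we have identified the semistable objects of all these dimension vectors, together with the relations of being a subobject or a quotient.

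A framed morphism between two bundles over the same point of $\fN_J(W)$ factors through its image in the abelian category of $\zeta_J$-semistable objects. Its kernel and cokernel are built from the $S_a$. Hence the existence of a framed morphism is preserved. Now $(F,F')\in\fB_{j,m}$ if and only if $F\neq F'$ and both receive framed morphisms from one bundle of class $[F]-[\OO_{C_j}(-m-1)]$, where the class of $F'$ is as in Lemma \ref{ihecke}. This proves the claim about $\fB_{j,m}$.

If $F|_{C_j}=\bigoplus_l\OO(d_l)\oplus\OO(-d_l)$, then $w_2(F)\cdot C_j$ is the parity of
$$\sum_l|d_l|=\dim\Hom(F,\OO_{C_j}(-1))=\dim\Ext^1(\OO_{C_j}(-1),F).$$
This number is the multiplicity of one of the $S_a$ in the head or the socle of $F$. So it is preserved too.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Each relation in Lemma \ref{presentation} involves at most two vertices. Choose a connected subdiagram $J$ of type A, with at least two vertices, which contains them. Fix the Chern classes of the source. The difference of the two sides of the relation is a morphism $R$ between summands of $\pi_{J*}\IC$. Since $\pi$ factors through $\pi_J$, it suffices to show that $R=0$.

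Suppose not. Choose a point $y$ in the support of $\operatorname{im}R$ for which the length of $\mathcal T$ at $p$ is minimal. By Lemma \ref{locality}, near $y$ we have $R=1\boxtimes R'\boxtimes1$, where $R'$ is the same expression for $\Gamma_J$ and $W_p$. In that model, every point other than $o$ has smaller length at the orbifold point. So near $o$, the sheaf $\operatorname{im}R'$ is nonzero and supported at $o$. By semisimplicity, $R'$ acts nontrivially on $V(W_p)$.

However, $\Gamma_J$ is cyclic, and $W_p$ has even dimension and trivial determinant. Hence each real character occurs in $W_p$ with even multiplicity, and $W_p$ is toral. This contradicts Corollary \ref{toral}. So all the relations hold.

The space $V(W)$ is the multiplicity space of a point in a polarized pure Hodge module, and it is spanned by algebraic cycles. By \cite[Th\'eor\`eme 5.3.1]{Saito}, its intersection form is definite for each choice of Chern classes, with sign $(-1)^{\dim/2}$. Our operators change the dimension by multiples of $4$, and the transpose of $\tau_i[\fB_{i,m}]$ is $\tau_i[\fB_{i,-m}]$. Thus $V(W)$ is unitary for the compact form of $\hk$.

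The grading by $c_2$ is bounded below and has finite-dimensional pieces. So $V(W)$ is a direct sum of unitary highest weight modules, and these are irreducible and integrable.
\end{proof}

\section{Highest weights}

\begin{proof}[Proof of Theorem \ref{weights}]
We first express $V(W)$ as an intersection. Put $\PP=\pi_*\IC$ and $\mathcal M=\Ext_T^*(\CC_o,\PP)$. The contracting action shows that $IH_c^*(\fS(W))$ is pure. Hence $\mathcal M$ is a free $\CC[\mathfrak t]$-module. Its part of degree zero is $V(W)$.

For a cocharacter $\eta$, localization embeds
$$V_\eta=\Hom(\CC_o,\Phi_\eta\PP)$$
in the degree zero part of $\mathcal M\otimes\CC(\mathfrak t)$. Its elements can have poles only along roots of $SO(2n)$ which do not vanish on $\eta$. If $\eta$ lies in the closure of the chamber of $\eta'$, then $V_\eta\subseteq V_{\eta'}$.

The residue of the identity of $\PP$ identifies $\Phi_\eta\PP$ with $\pi_*\Phi_\eta\IC$. By Proposition \ref{residue}, it turns these inclusions into the residue maps used above. Every root vanishes on one of the cocharacters $\eta=(\pm1,\dots,\pm1)$. Freeness of $\mathcal M$ therefore gives
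\begin{equation}\label{intersection}
V(W)=\bigcap_{\eta\in\{\pm1\}^n}V_\eta.
\end{equation}

By Corollary \ref{cartan}, each $V_\eta$ in \eqref{intersection} is the Cartan component of $\bigotimes_j\mathsf L_{\eta_j\nu_j}$. Its $\hg$-action does not depend on the order of the factors, so this identification is canonical up to a scalar. Suppose that two such cocharacters differ only in the $l$-th sign, and put that factor last. By Lemma \ref{twolevis} and \eqref{FK}, the two tensor products are identified by the map $\theta_l$ which implements $\theta$ on the $l$-th factor.

It remains to compute this intersection of Cartan components. Let $\Omega_{jl}$ be the mixed Casimir operator of $\hg$ on the $j$-th and $l$-th factors. On a tensor product of integrable irreducible highest weight modules, $\Omega_{jl}$ is Hermitian and is bounded above by the inner product of the two highest weights. The Cartan component is the subspace where all these bounds are attained \cite[Chapter 11]{Kac}. The same holds for the operators $\Omega^\fk_{jl}$ of $\hk$, where we use one Sugawara derivation for each simple factor. Since the embedding is conformal,
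$$\Omega_{jl}+\theta_l^{-1}\Omega_{jl}\theta_l=2\Omega^\fk_{jl}.$$

Hence \eqref{intersection} is the subspace of $\FF(U)$ on which every $\Omega^\fk_{jl}$ equals the average of the bounds for $(\nu_j,\nu_l)$ and $(\nu_j,-\nu_l)$. This is the sum of the Cartan components of those summands $\bigotimes_jL(\mu_j)$ for which every $(\mu_j,\mu_l)$ equals that average. Explicitly, the condition is
$$(\bar\mu_j,\bar\mu_l)-h_j-h_l=\tfrac12(\varpi_{\nu_j},\varpi_{\nu_l}+\varpi_{-\nu_l}).$$
Here $\bar\mu_j$ is the finite part of $\mu_j$, and $h_j\in\{0,1\}$ is the degree in which $L(\mu_j)$ starts. The weight $\varpi_\nu$ is the minuscule weight in the class $\nu$, with $\varpi_0=0$.

Substituting the weights in the table shows that this equality holds for every pair, except when $L(\mu_j)$ and $L(\mu_l)$ are the two different summands of one $\mathsf L_\nu$. In that case the left side is smaller by $1$. This gives the stated decomposition.
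\end{proof}

\end{document}
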